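\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Noncommutative Chern-Simons theory on curved manifolds and its exact anomaly}
\author{Claude}
\date{Autonomous unpublished manuscript}

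\begin{abstract}
We quantize Hamilton's noncommutative Chern-Simons theory on every closed oriented Riemannian manifold of odd dimension at least three. No counterterms arise, and the classical interaction solves the quantum master equation without correction; this was known for flat metrics, modulo constants. For a family of metrics we determine the failure of the quantum master equation to all orders. It is a single two-loop term, which is cancelled by a gravitational Chern-Simons functional. The proof rests on an exact integration formula for products of Mathai-Quillen forms. The same formula shows that the Bott-Taubes anomaly of Wilson lines vanishes in every degree above one. By a theorem of Poirier, the Chern-Simons series of a link therefore coincides with its Kontsevich integral.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{HamRG, HamBV}, Hamilton developed a version of Costello's effective field theory \cite{CosBook} in which Feynman graphs are replaced by ribbon graphs. His principal example is a noncommutative Chern-Simons theory, which gives rise to the $U(N)$ theories at all ranks. The concluding result of \cite{HamBV}, Theorem 7.8, says that this theory satisfies the quantum master equation (QME) modulo constants on a \emph{flat} compact oriented three-manifold. Curved manifolds are left open there.

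Let $M$ be any closed oriented manifold of dimension $n=2m+1\geq 3$, with a smooth family of Riemannian metrics parameterized by $X$. Our main result, Theorem \ref{thm_main}, states that the theory has no counterterms and that its effective interactions satisfy
\begin{equation} \label{eqn_intro}
(Q-d_X+\Delta_L)I[L]+\frac{1}{2}\{I[L],I[L]\}_L=\pm\frac{\nu^3-\gamma\nu}{24}\int_M p_m(\nabla).
\end{equation}
Here $\gamma$ counts the genus of a ribbon graph, $\nu$ counts its empty boundary components, and $p_m(\nabla)$ is the top Pontryagin form of the family. The right-hand side is an $(n-2)$-form on $X$. It vanishes for a single metric, so the uncorrected interaction is a quantization on every such manifold. For a family, \eqref{eqn_intro} says that the dependence on the metric is exact at two loops.

\subsection{Background}

\subsubsection{Quantization on curved manifolds}

Finiteness of perturbative Chern-Simons theory goes back to Axelrod-Singer \cite{AS1, AS2} and Kontsevich \cite{KonFeyn}. Costello \cite[\S 15]{CosBV} proved that the commutative theory solves his regularized QME on flat space, modulo constants. He then obtained a quantization on curved manifolds, again modulo constants, by gluing; see also \cite{CFG}. Gluing does not identify the local interaction that results. It is the route that \cite{HamBV} proposes for the noncommutative theory.

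Solutions of the QME on the finite-dimensional cohomology of the fields were constructed from configuration space integrals by Iacovino \cite{Iac} and Cattaneo-Mn\"ev \cite{CatMnev}. Cieliebak-Volkov \cite{CieVol} did this for ribbon graphs without empty boundary components, in all dimensions. We work instead with the heat kernel regularization on the full space of fields, at every length scale.

\subsubsection{The framing anomaly}

Axelrod and Singer showed that the metric dependence of the three-dimensional theory is, at each loop order, a universal multiple of the gravitational Chern-Simons functional, and they evaluated the multiple at two loops. Witten's solution \cite{Wit} predicts that the higher multiples vanish. In \cite{Iac} they appear as an undetermined power series.

Khoroshkin and Willwacher \cite{KhoWil} studied the corresponding equivariant integrals in their work on framed little disks. They proved that these form a Maurer-Cartan element which, in odd dimensions, is gauge equivalent to a series of two-vertex graphs. For $n=3$, the vanishing of the higher anomaly as a graph cohomology class can be read from their result, and we do not claim that statement as new. Equation \eqref{eqn_intro} is an identity of differential forms, with no gauge transformation, and Theorem \ref{thm_graphwise} shows that the relevant integrals vanish graph by graph.

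\subsubsection{The anomaly of Wilson lines}

Configuration space integrals for links have a second anomaly $\alpha$, found by Bott and Taubes \cite{BotTau}; see also \cite{AltFre, Thu}. Kontsevich asked whether the resulting link invariant equals the Kontsevich integral. Poirier \cite{Poi} proved that it does if $\alpha$ vanishes in all degrees above one. This vanishing was known in even degrees and up to degree six, see \cite{LesSurvey}. We prove it in general in Theorem \ref{thm_wilson}; we know of no earlier proof.

\subsubsection{Schwinger parameters and vanishing theorems}

We integrate over the positions of the vertices first, keeping the heat times of the edges as parameters. Compactifications of the space of these parameters were used by Wang \cite{Wang} and Wang-Williams \cite{WanWil} in flat space, and were combined with Getzler rescaling on K\"ahler manifolds by Wang-Yan \cite{WanYan}. We follow this strategy, using the sectors of Hepp \cite{Hepp}.

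The key step is Theorem \ref{thm_gauss}. In the absence of curvature it reduces to the parametric form of Kontsevich's two-dimensional vanishing lemma \cite{KonDQ}, which is proved in \cite{BalGai, WanWil}; see also \cite{BalHu}. Our addition is the exact dependence on the curvature. The idea of splitting off a rotating plane is the one behind the localization argument of \cite{KhoWil}.

\subsection{Layout of the paper}

Section \ref{sec_theory} recalls what we need from \cite{HamRG, HamBV}. Section \ref{sec_gauss} contains the integration formula. In Section \ref{sec_heat} we identify the short-time limit of the heat kernel, and in Section \ref{sec_schwinger} we use it to remove the cutoff from the Feynman amplitudes. The main theorem is proved in Section \ref{sec_main}. Section \ref{sec_config} treats configuration space integrals; it depends only on Section \ref{sec_gauss} and Lemma \ref{lem_sector}. An appendix records the heat kernel estimates that we use.

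\subsection{Notation and conventions}

The parameter space $X$ is a compact manifold with corners, for instance a point or a simplex. We put $\mathcal{A}:=\Omega^\bullet(X,\C)$, with differential $d_X$. For $n>3$, gradings are taken modulo two, as in \cite[\S 7.1]{HamBV}. Integration over a fiber is normalized so that it commutes with the differential of the base when the fiber is closed. A sign $\pm$ results from reordering odd quantities or from a choice of orientation, and never depends on a metric or a cutoff. We do not track the overall sign in \eqref{eqn_intro}. We write $\R_+:=(0,\infty)$.

\section{Noncommutative Chern-Simons theory} \label{sec_theory}

In this section we recall the theory and express its amplitudes as integrals of differential forms. Fix $M$ and a smooth family of metrics $g_p$, $p\in X$.

\subsection{The renormalization group flow}

The space of fields is $\mathcal{E}:=\Sigma\Omega^\bullet(M,\C)$. The operator $Q$ is the exterior derivative, and the gauge-fixing operator is its Hodge adjoint $d^*$. Let $K_t\in\mathcal{E}\hat{\otimes}\mathcal{E}\hat{\otimes}\mathcal{A}$ be the heat kernel of $[Q+d_X,d^*]$, and let
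\[ P(\eps,L):=\int_\eps^L(d^*\otimes 1)K_t\,dt. \]
Both tensors are symmetric in $\mathcal{E}$, see \cite[\S 2.1]{HamBV}.

Functionals are series of products of cyclic words in the continuous dual of $\mathcal{E}$, with coefficients in $\mathcal{A}[[\gamma,\nu]]$. The classical interaction is the cyclic word
\[ I(A_1,A_2,A_3):=\frac{(-1)^{|A_2|}}{3}\int_M A_1\wedge A_2\wedge A_3. \]
It satisfies $(Q-d_X)I=0$ and $\{I,I\}=0$, by Stokes' theorem and associativity. Its flow is
\[ W(I,P):=\sum_\Gamma\frac{\gamma^{g(\Gamma)}\nu^{b(\Gamma)}}{|\Aut(\Gamma)|}\,w_\Gamma(I,P). \]
The sum runs over connected trivalent ribbon graphs with legs. Here $g(\Gamma)$ is the genus and $b(\Gamma)$ is the number of boundary components without legs. The amplitude $F_\Gamma(I,P)$ contracts a copy of $P$ on each edge with the cyclic symmetrization of $I$ at each vertex; the symmetrization removes the factor $1/3$. The weight $w_\Gamma$ is this amplitude, read as a product of cyclic words. Finitely many graphs have a given $g$, $b$ and number of legs.

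We use the following consequence of \cite[Theorems 4.9 and 4.35]{HamRG}.

\begin{prop} \label{prop_prethy}
Suppose that $I[L]:=\lim_{\eps\to 0}W(I,P(\eps,L))$ exists for every $L>0$. Then the counterterms of $I$ vanish and $I[L]$ is a pretheory; that is, it is asymptotically local and satisfies the renormalization group equation.
\end{prop}

\subsection{The quantum master equation}

Contraction with $-K_L$ defines the bracket $\{-,-\}_L$ and the BV-Laplacian $\Delta_L$ of \cite[\S 5]{HamBV}. Set
\[ \mathcal{D}_L(J):=(Q-d_X+\Delta_L)J+\frac{1}{2}\{J,J\}_L. \]
A pretheory is a \emph{theory} if $\mathcal{D}_L(I[L])=0$ for all $L$. Fix $L$, and for $0<\eta\leq\eps<L$ define
\[ \mathcal{S}(\eps,\eta):=\sum_{(\Gamma,e)}\frac{\gamma^{g(\Gamma)}\nu^{b(\Gamma)}}{|\Aut(\Gamma,e)|}\,w_{(\Gamma,e)}\bigl(I;P(\eps,L),K_\eta\bigr). \]
In this sum the distinguished edge $e$ carries $K_\eta$ and the other edges carry $P(\eps,L)$.

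\begin{prop}[Hamilton] \label{prop_ham}
Put $J_\eta:=\Delta_\eta I+\frac{1}{2}\{I,I\}_\eta$. Then
\begin{align}
\label{eqn_defect}
\mathcal{D}_L\bigl(W(I,P(\eps,L))\bigr) &= -\mathcal{S}(\eps,\eps), \\
\label{eqn_contract}
\mathcal{S}(\eps,\eta) &= -\sum_{(\Gamma,v)}\frac{\gamma^{g(\Gamma)}\nu^{b(\Gamma)}}{|\Aut(\Gamma,v)|}\,w_{(\Gamma,v)}\bigl(I,J_\eta;P(\eps,L)\bigr).
\end{align}
The last sum is over connected stable ribbon graphs with a distinguished vertex $v$, which carries $J_\eta$ in place of $I$.
\end{prop}

These identities are established in the proof of \cite[Theorem 5.16]{HamBV}. The second is written there for $\eta=\eps$. Its proof consists of contracting the edge $e$, and uses no relation between the tensor on $e$ and the propagator.

\subsection{Amplitudes as integrals of forms}

Denote points of $X\times M\times M$ by $(p,x,y)$, and the exterior derivative on this product by $d$. Once the suspensions are removed, $K_t$ is, up to sign, the $n$-form $\kappa_t$ determined by
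\begin{equation} \label{eqn_heat}
\bigl(\partial_t+[d,d_y^*]\bigr)\kappa_t=0, \qquad \lim_{t\to 0}\kappa_t=\delta(y-x)\,d(y^1-x^1)\cdots d(y^n-x^n).
\end{equation}
The heat kernel and the propagator are both encoded in the form
\[ \bK:=\kappa_t-dt\wedge d_y^*\kappa_t \quad\text{on }\R_+\times X\times M\times M. \]
Symmetry in $\mathcal{E}$ means that $\bK$ changes sign when $x$ and $y$ are exchanged. Its pullback to the diagonal is therefore zero. Hence a graph in which some edge joins a vertex to itself has amplitude zero, and we discard such graphs from now on.

\begin{lemma} \label{lem_classical}
For fixed $\eps$, we have $\lim_{\eta\to 0}\mathcal{S}(\eps,\eta)=0$.
\end{lemma}

\begin{proof}
We have just seen that $\Delta_\eta I=0$. Since $I$ is local, $\{I,I\}_\eta$ tends to $\{I,I\}=0$ by \cite[Lemma 5.2]{HamBV}. Thus $J_\eta\to 0$. The kernel $P(\eps,L)$ is smooth, so each term of \eqref{eqn_contract} is a continuous linear function of $J_\eta$.
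\end{proof}

Let $\Gamma$ have vertex set $V$ and $E$ edges, and orient each edge $e$ from $e^-$ to $e^+$. A homogeneous input for the legs pulls back to a form $\phi$ on $M^V$. Define
\[ \Omega_\Gamma:=\int_{M^V}\prod_e\bK(t_e,p,x_{e^-},x_{e^+})\wedge\phi\ \in\ \Omega^\bullet(\R_+^E\times X). \]
The amplitudes, evaluated on this input, are
\begin{equation} \label{eqn_amplitudes}
\begin{split}
F_\Gamma(I,P(\eps,L)) &= \pm\int_{[\eps,L]^E}\Omega_\Gamma, \\
F_{(\Gamma,e)}(I;P(\eps,L),K_\eta) &= \pm\int_{\{t_e=\eta\}\times[\eps,L]^{E-1}}\Omega_\Gamma.
\end{split}
\end{equation}
The ribbon structure enters only through the signs. Because the wedge product is graded commutative and three suspensions meet at each vertex, reversing the cyclic order at one vertex reverses the sign of the amplitude.

\section{Gaussian integrals of Thom forms} \label{sec_gauss}

We now evaluate the integrals that will describe a collapsing subgraph. In this section the rank $n$ may have either parity.

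\subsection{The Mathai-Quillen form}

Let $F\to B$ be an oriented Euclidean vector bundle of rank $n$, with a metric connection $\nabla$. In an oriented orthonormal frame, let $\xi_a$ be the fiber coordinates and $R_{ab}$ the curvature matrix.

\begin{defi}
The Thom form of Mathai and Quillen \cite{MatQui} is
\begin{equation} \label{eqn_MQ}
\bU:=c_n\,e^{-|\xi|^2}\int d\chi\,\exp\Bigl(\sum_a\nabla\xi_a\,\chi_a-\frac{1}{4}\sum_{a,b}R_{ab}\chi_a\chi_b\Bigr).
\end{equation}
The $\chi_a$ are odd variables, $\int d\chi$ takes the coefficient of $\chi_1\cdots\chi_n$ written on the right, and the constant $c_n$ makes the fiber integral equal to one.
\end{defi}

This is a closed $n$-form on $F$. It is multiplicative under direct sums of bundles with connection, and $\xi\mapsto-\xi$ multiplies it by $(-1)^n$. In ranks one and two it is
\[ \bU_1=\pi^{-1/2}e^{-\xi^2}d\xi, \qquad \bU_2=\pi^{-1}e^{-|\xi|^2}\bigl(\nabla\xi_1\nabla\xi_2+\tfrac{1}{2}R_{12}\bigr). \]
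For $n=2m+1$, the top Pontryagin form $p_m(\nabla)$ is the component of degree $4m$ in $\det(1+R/2\pi)$.

\subsection{The integration formula}

Let $\lambda_1,\ldots,\lambda_E$ be linear forms on $\R^k$ that span its dual, and put $h:=E-k$. Each $\lambda_i$ defines a bundle map $F^{\oplus k}\to F$. For $r\in\R_+^E$, integrate over the fibers of $F^{\oplus k}$ to obtain
\[ G(F):=\int_{z\in F^{\oplus k}}\prod_{i=1}^E\bU\bigl(\lambda_i(z)/r_i\bigr)\ \in\ \Omega^\bullet(\R_+^E\times B). \]
The differentials $dr_i$ are retained. Let $\beta$ denote this integral for the trivial line bundle over a point. It is an $h$-form on $\R_+^E$.

\begin{theorem} \label{thm_gauss}
With the above notation:
\begin{enumerate}
\item \label{itm_gauss2}
If $n=2$, then $G(F)=(R_{12}/2\pi)^h$.
\item \label{itm_gaussodd}
If $n=2m+1$, then $G(F)=\pm p_m(\nabla)^{h/2}\,\beta$ when $h$ is even, and $G(F)=0$ when $h$ is odd.
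\end{enumerate}
\end{theorem}

\begin{proof}
Fix a point of $B$ and use a frame whose connection matrix vanishes there. Then $\nabla\xi=d\xi$ over that point, and $G(F)$ is obtained by substituting the curvature into a universal polynomial on $\mathfrak{so}(n)$ with values in $\Omega^\bullet(\R_+^E)$. This polynomial is $SO(n)$-invariant. We may compute it by treating the $R_{ab}$ as real numbers.

\eqref{itm_gauss2} We may assume that $c:=R_{12}/2$ is nonzero. Let $\ba,\bb\in\R^E$ collect the first and second components of the vectors $\lambda_i(z)/r_i$. Both range over the $k$-dimensional subspace
\[ \Lambda_r:=\{(\lambda_i(z)/r_i)_i : z\in\R^k\}\subset\R^E. \]
Locally in $r$, choose an $E\times k$ matrix $A$ whose columns are an orthonormal basis of $\Lambda_r$, and write $\ba=Aa$ and $\bb=Ab$. Then $(a,b)$ are coordinates on the fiber. They preserve its orientation, because the same linear substitution is made in both components. The integrand is
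\[ (c/\pi)^E\exp\bigl(-|a|^2-|b|^2+c^{-1}d\ba^T d\bb\bigr). \]

Let $D$ be the diagonal matrix with entries $-dr_i/r_i$, and put $C:=A^TDA$. The forms $d\ba-D\ba$ and $d\bb-D\bb$ take values in $\Lambda_r$, and $D^2=0$. Splitting along $\Lambda_r$ and its orthogonal complement gives
\[ d\ba^Td\bb=(A^Td\ba)^T(A^Td\bb)+\ba^TD(1-AA^T)D\bb=(A^Td\ba)^T(A^Td\bb)-a^TC^2b. \]
Modulo the $dr_i$, we have $A^Td\ba=da$ and $A^Td\bb=db$. Extracting the part of top degree along the fiber, we find
\[ G(F)=(c/\pi)^E\,c^{-k}\int_{\R^{2k}}\exp\bigl(-|a|^2-|b|^2-c^{-1}a^TC^2b\bigr)\,da\,db. \]
Since $C$ is a symmetric matrix of one-forms, $C^2$ is skew-symmetric. Integrating over $a$ and then over $b$ yields
\[ G(F)=(c/\pi)^h\det\bigl(1+C^4/4c^2\bigr)^{-1/2}. \]
Now $\Tr(C^{2j})=0$ for all $j\geq 1$, since moving one factor around the trace reverses its sign. The identity $\log\det=\Tr\log$ shows that the determinant is one.

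\eqref{itm_gaussodd} By invariance we may take $R$ to be block diagonal, with $m$ blocks of size two, having upper right entries $u_1,\ldots,u_m$, and one zero block. The Thom form factors accordingly, and so does the integral. By \eqref{itm_gauss2},
\[ G(F)=\pm\prod_{j=1}^m(u_j/2\pi)^h\cdot\beta. \]
The substitution $z\mapsto-z$ shows that $\beta=(-1)^{E+k}\beta$, so $\beta=0$ when $h$ is odd. Finally, $p_m=\prod_j(u_j/2\pi)^2$.
\end{proof}

The feature that we shall exploit is that, in odd rank, $G(F)$ has degree exactly $h$ in the $dr_i$, whatever the curvature.

\section{The heat kernel at short times} \label{sec_heat}

We return to the family of metrics on $M$. Here we show that $\bK$ degenerates to a Thom form as $t\to 0$. The method is Getzler's rescaling, cf.\ \cite{BGV}.

\subsection{Rescaled coordinates}

Let $\nabla$ be the following metric connection on the pullback of $TM$ to $X\times M$:
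\[ \nabla:=\nabla^{\mathrm{LC}}+d_X+\tfrac{1}{2}g^{-1}d_Xg. \]
In an orthonormal frame, its matrix is the skew-symmetric part of the matrix of $\nabla^{\mathrm{LC}}+d_X$. Let $\bU$ be its Thom form.

Identify the domain $O$ of an oriented chart of $M$ with an open subset of $\R^n$, and set
\[ r:=2\sqrt{t}, \qquad v:=y-x, \qquad \xi:=v/r\in\R^n=T_xM. \]

\begin{defi}
A function or form on $[0,\infty)\times X\times O\times\R^n$, in the coordinates $(r,p,x,\xi)$, is \emph{regular} if its coefficients are smooth and, together with all their derivatives, decay faster than any power of $|\xi|$, locally uniformly in $(r,p,x)$.
\end{defi}

\subsection{The limit of the heat form}

\begin{prop} \label{prop_heat}
For every $\zeta\in C_c^\infty(O)$, the form $\zeta(x)\zeta(y)\bK$ is regular. Its pullback to $r=0$ is $\zeta(x)^2\,\bU(\xi)$.
\end{prop}

\begin{proof}
\emph{Step 1: expansion.} Let $\tau_s$ be the dilation $(t,v)\mapsto(s^2t,sv)$. By Lemma \ref{lem_asymp}, near any point of the diagonal we have
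\[ \kappa_t=r^{-n}\sum_J f_J(r,p,x,v/r)\,dv^J, \]
where the $f_J$ are forms in $dp$ and $dx$ with regular coefficients. Taylor expansion in the first argument gives
\[ \tau_s^*\kappa\sim\sum_{\mu\geq-n}s^\mu\kappa^{(\mu)} \quad\text{as }s\to 0, \]
locally uniformly for $t>0$ and with all derivatives. Each $\kappa^{(\mu)}$ is a finite sum of terms $r^{a-n}f(p,x,v/r)\,dv^J$, where $f$ is a Schwartz function of its last argument, $a\geq 0$ and $a+|J|-n=\mu$.

A term with $a>0$ tends to zero in $L^1(dv)$ as $t\to 0$. By Lemma \ref{lem_asymp}, the only term with $a=0$ is the normalized Gaussian times $dv^1\cdots dv^n$. Consequently, as $t\to 0$,
\begin{equation} \label{eqn_initial}
\kappa^{(\mu)}\to 0\quad(\mu<0), \qquad \kappa^{(0)}\to\delta(v)\,dv^1\cdots dv^n.
\end{equation}

\emph{Step 2: the model equation.} Write $\partial_j:=\partial/\partial v^j$, let $\iota_j$ be contraction with this vector field, and let $\Upsilon^l_{jk}$ be the Christoffel symbols. The formula $d^*=-g^{ij}\iota_i\nabla^{\mathrm{LC}}_j$ gives $s^2\tau_s^*d_y^*=d_s^*\tau_s^*$, where
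\[ d_s^*:=-g^{ij}(x+sv)\,\iota_i\Bigl(\partial_j-\Upsilon^l_{jk}(x+sv)\,(dx^k+s\,dv^k)\,\iota_l\Bigr). \]
This operator is smooth in $s$ at $s=0$. By \eqref{eqn_heat}, the first nonzero $\kappa^{(\mu)}$ is annihilated by $\partial_t+H_0$, where $H_0:=[d,d_0^*]$.

The operator $H_0$ commutes with multiplication by forms on $X\times O$ and has constant coefficients in $v$. After Fourier transformation in $v$, the model equation is thus a linear ordinary differential equation in $t$ for each $(p,x)$ and each frequency. It follows from \eqref{eqn_initial} that $\kappa^{(\mu)}=0$ for $\mu<0$, and that $\kappa^{(0)}$ is determined by the model equation and its initial value. Hence
\[ \tau_s^*\bK\longrightarrow\bK^{(0)}:=\kappa^{(0)}-dt\wedge d_0^*\kappa^{(0)} \quad\text{as }s\to 0. \]

\emph{Step 3: the solution.} Introduce odd variables $\chi_j$ and real variables $q_j$, and extend $d$ by $d\chi_j=q_j$ and $dq_j=0$. This does not change $H_0$. Put
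\[ \mathbf{e}:=\exp\bigl(i\,d(\chi_jv^j)\bigr)=\exp\bigl(iq_jv^j-i\chi_j\,dv^j\bigr). \]
Then $\delta(v)\,dv^1\cdots dv^n=c\int dq\,d\chi\,\mathbf{e}$ for a constant $c\neq 0$. We have $d\mathbf{e}=0$, $\partial_j\mathbf{e}=iq_j\mathbf{e}$ and $\iota_j\mathbf{e}=i\chi_j\mathbf{e}$. Therefore
\[ d_0^*\mathbf{e}=\Psi\mathbf{e} \quad\text{and}\quad H_0\mathbf{e}=(d\Psi)\mathbf{e}, \quad\text{where }\Psi:=g^{jl}\chi_j\bigl(d\chi_l-\Upsilon^a_{lk}\,dx^k\chi_a\bigr). \]
Here $d\Psi$ is $g^{jl}q_jq_l$ plus nilpotent terms. So $\kappa^{(0)}=c\int dq\,d\chi\,e^{-t\,d\Psi}\mathbf{e}$. Including $t$ among the variables on which $d$ acts, we obtain
\[ \bK^{(0)}=c\int dq\,d\chi\,\exp d\bigl(i\chi_jv^j-t\Psi\bigr). \]

Choose an oriented orthonormal frame $e_a=e_a^j\,\partial/\partial x^j$, and change variables to $\chi'_a:=\sqrt{t}\,e_a^j\chi_j$ and $q'_a:=d\chi'_a$. The Berezinian is one. In this frame $\chi_jv^j=2\sum_a\chi'_a\xi_a$. Since $\chi'_a\chi'_b$ is skew-symmetric, only the skew-symmetric part of the connection matrix contributes to $\Psi$, and the term in $dt/t$ drops out. Thus $t\Psi=\sum_a\chi'_a\nabla\chi'_a$, and the exponent is
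\[ 2i\sum_a\nabla\chi'_a\,\xi_a-\sum_a(\nabla\chi'_a)^2+2i\sum_a\nabla\xi_a\,\chi'_a+\sum_{a,b}R_{ab}\chi'_a\chi'_b. \]
The variables $\nabla\chi'_a$ differ from $q'_a$ by nilpotent shifts, and integrating over them gives $\pi^{n/2}e^{-|\xi|^2}$. Taking $2i\chi'_a$ as new odd variables, we arrive at a constant multiple of \eqref{eqn_MQ}. The constant is one, because $\kappa^{(0)}$ has integral one in $v$. So $\bK^{(0)}=\bU(\xi)$.

\emph{Step 4: regularity.} In the coordinates $(r,p,x,\xi)$, write
\[ \zeta(x)\zeta(y)\bK=\psi+\frac{dr}{r}\wedge\psi', \]
where $\psi$ and $\psi'$ do not involve $dr$. By Lemma \ref{lem_asymp}, both become regular after multiplication by a power of $r$. In these coordinates $\tau_s$ is simply $r\mapsto sr$. Steps 2 and 3 therefore show that $\psi\to\zeta(x)^2\bU$ and $\psi'\to 0$ as $r\to 0$. By Taylor's theorem, $\psi$ and $\psi'/r$ are regular.
\end{proof}

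\section{Feynman integrals in Schwinger parameters} \label{sec_schwinger}

In this section we compute the limits of the amplitudes \eqref{eqn_amplitudes}. We use $r_e:=2\sqrt{t_e}$ as coordinates and put $\ell:=2\sqrt{L}$.

\subsection{Sectors}

Each numbering of the edges determines a sector $0<r_1\leq\cdots\leq r_E\leq\ell$. We parameterize it by $\rho\in(0,1]^E$, where
\[ r_i=\ell\,\rho_i\rho_{i+1}\cdots\rho_E. \]

\begin{lemma} \label{lem_sector}
Let $\lambda_1,\ldots,\lambda_E$ span the dual of $\R^k$, and put $\xi_i:=\lambda_i(z)/r_i$ for $z\in(\R^n)^k$. Let $T$ be the set of $i$ for which $\lambda_i$ is not in the span of its predecessors. Then $\xi_T:=(\xi_i)_{i\in T}$ is a system of linear coordinates on $(\R^n)^k$, in which $z$ is a polynomial in $\rho$ and $\xi_T$. Moreover, there are constants $c_{ji}$ such that
\begin{equation} \label{eqn_sector}
\xi_j=\sum_{i\in T,\ i<j}c_{ji}\,\rho_i\cdots\rho_{j-1}\,\xi_i \quad\text{for }j\notin T.
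\end{equation}
\end{lemma}

\begin{proof}
The $\lambda_i$ with $i\in T$ form a basis, so $z$ is a linear function of the $r_i\xi_i$ with $i\in T$. For $j\notin T$, write $\lambda_j=\sum_{i\in T,\,i<j}c_{ji}\lambda_i$ and use $r_i/r_j=\rho_i\cdots\rho_{j-1}$.
\end{proof}

By the \emph{theta graph} we mean two vertices joined by three edges, with no legs.

\begin{prop} \label{prop_faces}
Let $\Gamma$ be a connected trivalent graph, and fix a sector.
\begin{enumerate}
\item \label{itm_faces1}
The form $\Omega_\Gamma$ extends smoothly to $[0,1]^E\times X$.
\item \label{itm_faces2}
For $j\geq 2$, its integral over the face $\rho_j=0$ vanishes, unless $\Gamma$ is the theta graph and $j=3$.
\item \label{itm_faces3}
For the theta graph, the pullback of $\Omega_\Gamma$ to $\rho_3=0$ is $\pm\beta\int_Mp_m(\nabla)$, where $\beta=\int_{z\in\R}\prod_{i=1}^3\bU_1(z/r_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
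Any finite subset of $M$ lies in the domain $O$ of an oriented chart, which need not be connected. Using a partition of unity, we may assume that $\phi$ has compact support in $O^V$. Choose $\zeta\in C_c^\infty(O)$ equal to one near all the projections of this support. We may then replace $\bK$ by $\zeta(x)\zeta(y)\bK$.

Let $x_0$ be the position of one vertex. Apply Lemma \ref{lem_sector} to the linear forms $x_{e^+}-x_{e^-}$ on $\R^V/\R$, which span the dual because $\Gamma$ is connected. The set $T$ is a spanning tree, and $(x_0,\xi_T)$ are coordinates on $(\R^n)^V$. The position of every vertex, every $r_e$ and every $\xi_e$ is a polynomial in $(\rho,x_0,\xi_T)$.

By Proposition \ref{prop_heat}, the integrand of $\Omega_\Gamma$ is therefore smooth for $\rho\in[0,1]^E$. It has compact support in $x_0$. The factor belonging to $e\in T$ decays rapidly in $\xi_e$, while every factor grows at most polynomially in $\xi_T$. The same holds for all derivatives. Differentiating under the integral sign proves \eqref{itm_faces1}.

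Now restrict to the interior of the face $\rho_j=0$. Let $S$ be the subgraph formed by the edges $1,\ldots,j$, and put $k:=|T\cap S|$. This is the number of vertices of $S$ minus the number of its components. On the face, $r_1=\cdots=r_j=0$, and the vertices of each component $S'$ of $S$ have a common position $x_{S'}$.

By \eqref{eqn_sector}, the positions of the vertices and the variables $r_f$ and $\xi_f$ with $f>j$ are independent of $\xi_{T\cap S}$ and of $\rho_1,\ldots,\rho_{j-1}$. Indeed, every coefficient through which they could depend on these variables contains $\rho_j$. Only the edges of $S$ involve these variables. By Proposition \ref{prop_heat}, an edge $e$ of $S'$ contributes $\bU(\xi_e)$, at the base point $(p,x_{S'})$.

Integrate first over $\xi_{T\cap S}$. For each component $S'$ we get an integral of the type considered in Theorem \ref{thm_gauss}, with parameters $r_i/r_j=\rho_i\cdots\rho_{j-1}$. By part \eqref{itm_gaussodd} of that theorem, the product of these integrals has degree exactly $j-k$ in $d\rho_1,\ldots,d\rho_{j-1}$, and it vanishes if $j-k$ is odd.

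The integral over the face can be nonzero only if this degree is $j-1$. So $k=1$ and $j$ is odd. Since no edge joins a vertex to itself, $k=1$ means that all the edges of $S$ join the same two vertices. If $j\geq 2$, trivalence then forces $j=3$ and $\Gamma=S$. This proves \eqref{itm_faces2}. In the remaining case Theorem \ref{thm_gauss} gives $\pm p_m(\nabla)\beta$. Integrating over $x_0$ and summing over the partition of unity proves \eqref{itm_faces3}.
\end{proof}

\subsection{Removing the cutoff}

Abbreviate $F(\eps,\eta):=F_{(\Gamma,e)}(I;P(\eps,L),K_\eta)$.

\begin{prop} \label{prop_limits}
Let $\Gamma$ be a connected trivalent ribbon graph, and let $e$ be one of its edges.
\begin{enumerate}
\item \label{itm_limits1}
The amplitude $F_\Gamma(I,P(\eps,L))$ converges as $\eps\to 0$.
\item \label{itm_limits2}
The limits in the expression
\[ \lim_{\eps\to 0}F(\eps,\eps)-\lim_{\eps\to 0}\lim_{\eta\to 0}F(\eps,\eta) \]
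exist. The difference equals $\pm\frac{1}{12}\int_Mp_m(\nabla)$ if the underlying graph is the theta graph, and is zero otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
By the Banach-Steinhaus theorem, it is enough to prove convergence in $\mathcal{A}$ on each input for the legs. In each sector, $\Omega_\Gamma$ is smooth on a compact cube. Together with \eqref{eqn_amplitudes}, this proves \eqref{itm_limits1}.

For $\eta\leq\eps$, the domain of integration of $F(\eps,\eta)$ lies in the sectors in which $e$ is the first edge. In such a sector it is the hypersurface
\[ \rho_1=\frac{\sqrt{\eta/L}}{\rho_2\cdots\rho_E}, \qquad \rho_2\cdots\rho_E\geq\sqrt{\eps/L}. \]
We co-orient this hypersurface, and all the faces $\rho_j=0$, in the direction of increasing $\rho_1\cdots\rho_E$. If we let $\eta\to 0$ and then $\eps\to 0$, the integral tends to the integral over the face $\rho_1=0$.

For $\eta=\eps$, the hypersurface is the whole level set $\rho_1\cdots\rho_E=\sqrt{\eps/L}$. Apply Stokes' theorem to the part of the cube below this level set, treating $p\in X$ as a parameter. The volume of this region tends to zero with $\eps$, and so does the area of its intersection with each face $\rho_i=1$. Since $\Omega_\Gamma$ is smooth on the cube, the integral over the level set tends to the sum of the integrals over all the faces $\rho_j=0$.

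The difference in \eqref{itm_limits2} is thus the contribution of the faces with $j\geq 2$. By Proposition \ref{prop_faces}, it vanishes unless $\Gamma$ is the theta graph.

For the theta graph, label the edges so that $e$ is edge $1$, and put $s_i:=r_1/r_i$. Two sectors contribute, and their last faces fill the square $(s_2,s_3)\in[0,1]^2$. The orientation $dr_2\,dr_3$ of the original domain induces $ds_2\,ds_3$ on both halves. The integral of $\beta$ over the square is, up to sign, the integral of $\bU_1(\xi_1)\bU_1(\xi_2)\bU_1(\xi_3)$ along the map
\[ \R\times[0,1]^2\to\R^3, \qquad (\xi,s_2,s_3)\mapsto(\xi,s_2\xi,s_3\xi). \]
Away from $\xi=0$ this map is injective, with positive Jacobian $\xi^2$. Its image consists of the triples whose entries have a common sign and whose first entry is the largest in absolute value. The Gaussian measure of this set is $\frac{1}{4}\cdot\frac{1}{3}=\frac{1}{12}$.
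\end{proof}

\section{Quantization in an arbitrary metric} \label{sec_main}

We can now prove the main theorem and draw its consequences.

\subsection{The exact quantum master equation}

\begin{theorem} \label{thm_main}
Let $M$ be a closed oriented manifold of dimension $n=2m+1\geq 3$, with a smooth family of Riemannian metrics parameterized by $X$.
\begin{enumerate}
\item \label{itm_main1}
All the counterterms of noncommutative Chern-Simons theory vanish, including the constant ones, and $I[L]:=\lim_{\eps\to 0}W(I,P(\eps,L))$ is a pretheory.
\item \label{itm_main2}
There is a sign $\varsigma_n$, depending only on $n$, such that for all $L>0$,
\[ (Q-d_X+\Delta_L)I[L]+\frac{1}{2}\{I[L],I[L]\}_L=\frac{\varsigma_n}{24}\,(\nu^3-\gamma\nu)\int_Mp_m(\nabla). \]
\item \label{itm_main3}
If $\dim X<n-2$, then $I[L]$ is a theory. In particular, this holds for every single Riemannian metric on $M$.
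\end{enumerate}
\end{theorem}

\begin{proof}
Part \eqref{itm_main1} follows from Proposition \ref{prop_limits}\eqref{itm_limits1} and Proposition \ref{prop_prethy}.

Since $K_L$ is smooth, $\mathcal{D}_L$ is sequentially continuous. By \eqref{eqn_defect} and Lemma \ref{lem_classical},
\[ \mathcal{D}_L(I[L])=-\lim_{\eps\to 0}\mathcal{S}(\eps,\eps)=-\Bigl(\lim_{\eps\to 0}\mathcal{S}(\eps,\eps)-\lim_{\eps\to 0}\lim_{\eta\to 0}\mathcal{S}(\eps,\eta)\Bigr). \]
By Proposition \ref{prop_limits}\eqref{itm_limits2}, only the theta graph contributes to the right-hand side.

The theta graph has two ribbon structures. One has genus zero and three boundary components, and the other has genus one and one boundary component. Each has six automorphisms, which act transitively on the edges. So each gives a single pair $(\Gamma,e)$, with $|\Aut(\Gamma,e)|=2$. The two structures differ by reversing the cyclic order at one vertex, so their amplitudes are opposite. The total is
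\[ \pm\frac{1}{2}\,(\nu^3-\gamma\nu)\cdot\frac{1}{12}\int_Mp_m(\nabla). \]
The sign arises from reordering forms and suspensions in this one graph, and so depends only on $n$. This proves \eqref{itm_main2}.

The form $\int_Mp_m(\nabla)$ has degree $4m-n=n-2$ on $X$, which gives \eqref{itm_main3}.
\end{proof}

\begin{rem}
For a single metric, a constant term in the QME is excluded by degree alone. The constants matter for the counterterms, and for families. For $n=3$, the one-form $\int_Mp_1(\nabla)$ is the variation of the Chern-Simons invariant of the metric, whose critical points are the locally conformally flat metrics \cite{CheSim}. The bound on $\dim X$ in \eqref{itm_main3} is therefore sharp for $n=3$.
\end{rem}

\subsection{Independence of the metric}

Fix a connection $\nabla^0$ on $TM$, for example the flat connection of a framing when $n=3$. Its form $p_m(\nabla^0)$ vanishes, since $4m>n$. Let $\mathrm{CS}\in\Omega^{n-3}(X)$ be the integral over $M$ of the transgression form of $p_m$ from $\nabla^0$ to $\nabla$. Then $d_X\mathrm{CS}=\int_Mp_m(\nabla)$.

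\begin{cor} \label{cor_metric}
For every family of metrics, the interactions
\[ I[L]+\frac{\varsigma_n}{24}\,(\nu^3-\gamma\nu)\,\mathrm{CS} \]
form a theory, and this construction commutes with pullback in $X$. The theories assigned in this way to any two metrics are equivalent in the sense of \cite[\S 6.2.1]{HamBV}.
\end{cor}

\begin{proof}
The added term is a constant functional of loop number two. It is local, it is unchanged by the flow, and it is annihilated by $Q$, $\Delta_L$ and the bracket. Its only effect on $\mathcal{D}_L$ is through $-d_X$, which cancels the right-hand side of Theorem \ref{thm_main}\eqref{itm_main2}. Every ingredient commutes with pullback in $X$. For the last claim, take the line segment between the two metrics.
\end{proof}

\begin{rem}
The Hodge gauge is nonnegative in the sense of \cite[\S 6.2.2]{HamBV}. The results of that section therefore apply to every closed oriented Riemannian three-manifold. The limit $L\to\infty$ exists and gives a solution of the noncommutative QME on $H^\bullet(M)$, with its full dependence on $\gamma$ and $\nu$.
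\end{rem}

\subsection{The large $N$ correspondence}

The maps of \cite[\S 6.1.4]{HamBV} take $I$ to the $U(N)$ Chern-Simons interaction. They intertwine the flows and the master equations, and they send the constant $\gamma^i\nu^j$ to $N^j\hbar^{2i+j-1}$. Applying them to Theorem \ref{thm_main} gives the following.

\begin{cor}
For every family of metrics, $U(N)$ Chern-Simons theory has no counterterms, and its effective interactions $I_N[L]$ satisfy
\[ (Q-d_X+\hbar\Delta_L)I_N[L]+\frac{1}{2}\{I_N[L],I_N[L]\}_L=\varsigma_n\,\hbar^2\,\frac{N^3-N}{24}\int_Mp_m(\nabla). \]
\end{cor}

\begin{rem}
The coefficient agrees with the framing factor $\exp(2\pi ic/24)$ of \cite{Wit}. For $SU(N)$ at level $k$, with $\hbar=2\pi i/(k+N)$, we have
\[ \frac{2\pi ic}{24}=\frac{2\pi i(N^2-1)}{24}-\hbar\,\frac{N^3-N}{24}. \]
The first term belongs to the determinant of the free theory, which is not part of the interaction. The second matches the coefficient in $I_N[L]/\hbar$, up to the sign that we have not tracked.
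\end{rem}

\section{Anomalies of configuration space integrals} \label{sec_config}

We now apply Theorem \ref{thm_gauss} to the two anomalies as they are usually defined, by integrals over configurations of points in a vector space.

\subsection{The Schwinger representation}

Let $F\to B$ be as in Section \ref{sec_gauss}, of odd rank $n\geq 3$. Integrating $\bU$ along the rays from the origin gives an $(n-1)$-form $\omega_\nabla$ on the unit sphere bundle, which we normalize to have fiber integral one. This is the global angular form. Since $\bU$ is closed and odd under $\xi\mapsto-\xi$, it pulls back to zero on the zero section, and $\omega_\nabla$ is closed and odd under the antipodal map. For the trivial connection, $\omega_\nabla$ is the round volume form of total mass one. For a nonzero vector $x$, we write $\omega_\nabla(x)$ for its pullback along $x\mapsto x/|x|$.

Suppose that $F=F'\oplus F''$ is an orthogonal splitting, where $F''$ may be zero. Let $\lambda'_1,\ldots,\lambda'_E$ span the dual of $\R^{k'}$, and let $\lambda''_1,\ldots,\lambda''_E$ span the dual of $\R^{k''}$. On $Z:=(F')^{\oplus k'}\oplus(F'')^{\oplus k''}$, define $x_i:=\lambda'_i(z')+\lambda''_i(z'')$. Let $Z^\circ\subset Z$ be a subbundle of open cones on which no $x_i$ vanishes.

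\begin{lemma} \label{lem_schwinger}
As forms on $B$,
\[ \int_{Z^\circ/\R_+}\prod_{i=1}^E\omega_\nabla(x_i)=\pm\int_{\R_+^E/\R_+}\int_{Z^\circ}\prod_{i=1}^E\bU(x_i/r_i). \]
\end{lemma}

\begin{proof}
The form $\prod_i\bU(x_i/r_i)$ descends to the quotient of $Z^\circ\times\R_+^E$ by simultaneous dilations. This quotient fibers over both $Z^\circ/\R_+$ and $\R_+^E/\R_+$. The two sides are the two iterated integrals, so it suffices to check absolute convergence.

In the sector $r_1\leq\cdots\leq r_E=1$, apply Lemma \ref{lem_sector} separately to the $\lambda'_i$ and to the $\lambda''_i$. In the resulting coordinates, and locally on $B$, the coefficients of the integrand are bounded by a polynomial times a Gaussian, uniformly for $\rho\in[0,1]^{E-1}$.
\end{proof}

\subsection{The framing anomaly}

Let $S_V(F)$ be the bundle of injective maps from a finite set $V$ to the fibers of $F$, modulo translations and dilations.

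\begin{theorem} \label{thm_graphwise}
Let $\Gamma$ be a connected graph with vertex set $V$, of arbitrary valences, in which no edge joins a vertex to itself. If $|V|\geq 3$, then the following form on $B$ is identically zero:
\[ \int_{S_V(F)}\prod_e\omega_\nabla(x_{e^+}-x_{e^-}). \]
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem_schwinger} with $F''=0$ and $k'=|V|-1$. The complement of $Z^\circ$ has measure zero, so the inner integral is $G(F)$. By Theorem \ref{thm_gauss}, it has degree $E-|V|+1$ in the $dr_i$. This is less than the dimension $E-1$ of $\R_+^E/\R_+$.
\end{proof}

For $n=3$ and trivalent graphs, these are the integrals that make up the anomaly in \cite{AS2, Iac}. Every term beyond two loops is therefore zero.

\subsection{The anomaly of Wilson lines}

\subsubsection{Definition of the anomaly}

We follow \cite[\S\S 3, 4, 6]{LesSurvey}, including its orientation conventions. A connected Jacobi diagram $\Gamma$ on $\R$ is a connected graph with a nonempty ordered set $V_1$ of univalent vertices and a set $V_3$ of cyclically oriented trivalent vertices, in which no edge joins a vertex to itself. Its degree $q$ is half the number of vertices. Counting half-edges gives
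\begin{equation} \label{eqn_degree}
q=E-|V_3|.
\end{equation}
Let $[\Gamma]$ be its class modulo the AS and STU relations, which imply the IHX relation.

For $\bv\in S^2$, consider the injective maps $V_1\sqcup V_3\to\R^3$ that send $V_1$ into the line $\R\bv$ in the given order, modulo dilations and translations along $\bv$. These form a bundle $\hat{C}(\Gamma)$ over $S^2$, whose total space has dimension $2E$. For a metric connection $\nabla$ on the trivial bundle $F:=S^2\times\R^3$, put
\[ \alpha_q(\nabla):=\sum_{\deg\Gamma=q}\frac{[\Gamma]}{|\Aut(\Gamma)|}\int_{\hat{C}(\Gamma)}\prod_e\omega_\nabla(x_{e^+}-x_{e^-}). \]
The sum is over connected diagrams, taken up to the orientations of their vertices. The \emph{Bott-Taubes anomaly} $\alpha_q$ is the value of $\alpha_q(\nabla)$ at the trivial connection.

\subsubsection{Changing the connection}

The next lemma is the standard cancellation of faces from \cite{KonFeyn, BotTau, AltFre, Thu}. We go through it because our forms depend on the point of $S^2$.

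\begin{lemma} \label{lem_connection}
For $q\geq 2$, the element $\alpha_q(\nabla)$ does not depend on $\nabla$.
\end{lemma}

\begin{proof}
Join two metric connections by a metric connection over $[0,1]\times S^2$, and let $\omega$ be its angular form. We shall use only that $\omega$ is closed, is odd under the antipodal map, and has fiber integral one.

The fibers of $\hat{C}(\Gamma)$ have a compactification of Fulton-MacPherson type, on which the directions of the edges extend smoothly and Stokes' theorem applies; see \cite{BotTau, Poi, LesBook}. Its faces of codimension one are indexed by the proper subsets $A$ of vertices, with $|A|\geq 2$, whose univalent members are consecutive. A point of such a face consists of a configuration of the contracted diagram $\Gamma/A$ and an infinitesimal configuration of $A$. By Stokes' theorem, the difference of the two values of $\alpha_q$ is the weighted sum of the integrals of $\prod_e\omega$ over these faces, taken over the base $[0,1]\times S^2$.

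Call a face \emph{principal} if $A$ is a pair of univalent vertices, or a pair of vertices joined by exactly one edge. Suppose first that the face is not principal. As $\Gamma$ is connected, some $a\in A$ is joined to a vertex outside $A$. At most two edges join $a$ to $A$, and if there is at least one then $a$ is trivalent.
\begin{itemize}
\item
If there is no such edge, move $a$ in the direction $\bv$ within the infinitesimal configuration. If there is exactly one, then $|A|\geq 3$, and we slide $a$ along that edge. In both cases we get a vector field on the face that is nonzero almost everywhere and changes the direction of no edge. The integrand has top degree, so it vanishes.
\item
If there are two, with other ends $b$ and $c$ (possibly equal), use Kontsevich's involution $x_a\mapsto x_b+x_c-x_a$, which is defined almost everywhere. It reverses the orientation of the face. It preserves the integrand, because $\omega$ is a two-form that is odd under the antipodal map. So the integral vanishes.
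\end{itemize}

On a principal face, integrating out the direction of the collapsed edge, if there is one, gives the factor one. What is left is, up to sign, the integral of the remaining forms over the configurations of $\Gamma/A$. It is the same for the three diagrams having this contraction, and these form an IHX or an STU relation. The signs and symmetry factors do not involve $\omega$. They are the ones in the proof of isotopy invariance \cite{AltFre, Thu}, and the three terms cancel by that relation.

One case remains, because the sum contains only connected diagrams. In an STU relation, the diagram with the extra trivalent vertex may be connected while the other two are not. Then $\Gamma/A$ consists of two pieces that meet only at the collapsed point on the line. Dilating one piece about this point changes the direction of no edge and is not a global dilation. So this face contributes zero as well.
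\end{proof}

\subsubsection{Vanishing of the anomaly}

\begin{theorem} \label{thm_wilson}
The Bott-Taubes anomaly satisfies $\alpha_q=0$ for all $q\geq 2$.
\end{theorem}

\begin{proof}
Split $F$ as $F'\oplus F''$, where $F'=\R\bv$ and $F''=\bv^\perp$. By Lemma \ref{lem_connection}, we may compute $\alpha_q$ with a connection $\nabla$ that preserves this splitting. Then $\bU=\bU_1\bU_2$.

Fix $\Gamma$. A configuration modulo translation consists of its components $z'\in\R^{V_1\sqcup V_3}/\R$ along $\bv$, and the transverse positions $z''\in(F'')^{V_3}$ of the trivalent vertices. The univalent vertices have transverse position zero. The edge differences span the dual of $\R^{V_1\sqcup V_3}/\R$, since $\Gamma$ is connected. They also span the dual of $\R^{V_3}$, since in addition $V_1$ is nonempty. Thus Lemma \ref{lem_schwinger} applies.

The order of the univalent vertices constrains only $z'$. Hence, up to a set of measure zero, $z''$ ranges over the whole of $(F'')^{V_3}$. We integrate over $z''$ first. By Theorem \ref{thm_gauss}\eqref{itm_gauss2} and \eqref{eqn_degree}, the result is
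\[ \int_{z''}\prod_e\bU_2\bigl(\lambda''_e(z'')/r_e\bigr)=(R_{12}/2\pi)^q, \]
where $R_{12}$ is the curvature of $F''$. This is a form of degree $2q$ on $S^2$, so it vanishes for $q\geq 2$. Every term of $\alpha_q(\nabla)$ is therefore zero.
\end{proof}

For $q=1$, the same calculation gives half the Euler number of $S^2$, which is the correct value of the integral for a single chord.

Let $Z^0_{\mathrm{CS}}$ be the Chern-Simons series of a link in $\R^3$; that is, the sum of its configuration space integrals, evaluated on a representative whose components have zero Gauss self-linking integrals. Poirier's theorem \cite{Poi}, in the form stated in \cite[\S 6]{LesSurvey}, says that if $\alpha_q=0$ for all $q\geq 2$, then $Z^0_{\mathrm{CS}}$ equals the Kontsevich integral of the zero-framed link. We conclude:

\begin{cor}
For every link in $\R^3$, the Chern-Simons series $Z^0_{\mathrm{CS}}$ is equal to the Kontsevich integral of the link with the zero framing, normalized as in \cite{LesSurvey}.
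\end{cor}

\appendix
\section{Heat kernel asymptotics}

At each $p\in X$, the operator $[d,d_y^*]$ is a generalized Laplacian on the bundle $\Lambda^\bullet T_p^*X\otimes\Lambda^\bullet T^*M$ over $M$, and it depends smoothly on $p$. We use the standard expansion of its heat kernel, see \cite[Theorem 2.30 and \S 2.7]{BGV}. There are smooth kernels $\Phi_i(p,x,y)$, supported in an arbitrarily small neighborhood of the diagonal, with the following properties. The kernel $\Phi_0$ is the identity on the diagonal. For any $a$ and $b$, the difference between the heat kernel and
\[ (4\pi t)^{-n/2}e^{-\dist(x,y)^2/4t}\sum_{i\leq i_0}t^i\Phi_i \]
is $O(t^a)$ as $t\to 0$, together with its derivatives of order at most $b$ in $(t,p,x,y)$, provided that $i_0$ is large enough.

\begin{lemma} \label{lem_asymp}
In the notation of Section \ref{sec_heat}, for $\zeta\in C_c^\infty(O)$ we have
\[ \zeta(x)\zeta(y)\kappa_t=r^{-n}\sum_Jf_J(r,p,x,\xi)\,dv^J, \]
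where the $f_J$ are forms in $dp$ and $dx$ with regular coefficients. At $r=0$ they all vanish, except that
\[ f_{\{1,\ldots,n\}}(0,p,x,\xi)=\zeta(x)^2\,\pi^{-n/2}\sqrt{\det g}\;e^{-g(\xi,\xi)}. \]
\end{lemma}

\begin{proof}
Near the diagonal, $\dist(x,x+v)^2=G_{ij}(p,x,v)v^iv^j$, where $G$ is smooth and positive definite and equals $g$ at $v=0$. The exponential in the expansion is then $\exp(-G_{ij}(p,x,r\xi)\xi^i\xi^j)$, and $4\pi t=\pi r^2$. So each term of the expansion, multiplied by $r^n\zeta(x)\zeta(y)$, has regular coefficients.

The remainder, multiplied by $\zeta(x)\zeta(y)$, is supported where $|\xi|=O(1/r)$. Each derivative in $(r,p,x,\xi)$, and each factor of $|\xi|$, therefore costs at most a fixed power of $1/r$. For large $i_0$, any given finite set of weighted derivatives of the remainder tends to zero with $r$. This proves regularity.

The value at $r=0$ comes from $\Phi_0$ on the diagonal. By the initial condition in \eqref{eqn_heat}, the identity corresponds to the form $\sqrt{\det g}\;dv^1\cdots dv^n$.
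\end{proof}

\end{document}
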